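\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{keyprop}{Key Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\wh}{\widehat}

\title[Almost twin primes beyond the square-root barrier]{Goldbach's problem with almost twin primes beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that all but $O(N^{1/6})$ integers $m\le N$ with $m\equiv 4\pmod 6$ are of the form $p_1+p_2$, where $p_1+2$ has at most two prime factors and $p_2+2$ has boundedly many. If $p_2+2$ may have at most eleven prime factors, there are $O(N^{15/32})$ exceptions. We also show that all but $O(N^{1/6})$ even $m\le N$ are sums of two primes that both lie in bounded clusters of primes. The proofs use the recently established zero-free half-plane for Dirichlet $L$-functions. Their main ingredient is a sieve-weighted Type II estimate for averages over an arbitrary set of shifts, which we obtain by reducing to the case of an arithmetic progression.
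\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Introduction and proof methods}

\section{Introduction}

This paper concerns the integers that fail to be sums of two almost twin primes. Let $\PP$ be the set of primes and $\PP_k$ the set of positive integers with at most $k$ prime factors, counted with multiplicity. A prime $p$ with $p+2\in\PP_2$ is called a Chen prime, after \cite{chen}. Following Grimmelt and Ter\"av\"ainen \cite{gt1}, we let $E(N,k_1,k_2)$ count the $m\le N$ with $m\equiv4\pmod 6$ that have no representation
\[
m=p_1+p_2,\qquad p_i\in\PP,\quad p_i+2\in\PP_{k_i}.
\]
Conjecturally $E(N,1,1)$ is bounded. Our first result is the following.

\begin{theorem}\label{MT1}
There is an absolute constant $k$ such that
\[
E(N,2,k)\ll N^{1/6}.
\]
\end{theorem}

With a larger exponent, still below $1/2$, we can make $k$ explicit.

\begin{theorem}\label{MT2}
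We have $E(N,2,11)\ll N^{15/32}$. More generally, for $k\ge 11$,
\[
E(N,2,k)\ll_k N^{\theta_k},\qquad \theta_k=\max\Big\{\frac13+\frac{3}{3k-1},\ \frac{15}{3k-1}\Big\}.
\]
\end{theorem}

Tolev \cite{tolev} and Matom\"aki \cite{mat} saved an arbitrary power of $\log N$ in $E(N,5,7)$ and $E(N,2,7)$, respectively. Grimmelt and Ter\"av\"ainen proved that $E(N,2,3)\ll N^{1-\delta}$ in \cite{gt1} and that $E(N,2,2)\ll N^{1-\delta}$ in \cite{gt2}, each time for an unspecified $\delta>0$.

It is instructive to compare with the bounds in the literature for Goldbach's problem with no condition on $p_i+2$. Montgomery and Vaughan \cite{mv} obtained the first power saving. After OpenAI \cite{oai} proved that Dirichlet $L$-functions have no zeros in $\operatorname{Re}s>7/8$, Pintz and Alth\"ofer \cite{pa} reached $N^{7/12+\varepsilon}$, and Li and Liu \cite{ll} reached $N^{1/2}(\log N)^{100}$. The exponent $1/2$ is also the one that Hardy and Littlewood \cite{hl} obtained in 1924 from the Generalised Riemann Hypothesis; see also Goldston \cite{gold}. Theorems \ref{MT1} and \ref{MT2} pass this barrier with both primes almost twin.

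All our results rely on \cite{oai}, which we quote as Theorem \ref{QRH}. Any fixed zero-free half-plane would serve equally well.

\subsection{Primes in bounded clusters}

The bounded gaps theorems give a second notion of almost twin prime. Matom\"aki and Shao \cite{ms} solved the ternary Goldbach problem with such primes, and it is noted in \cite[Section 2.1]{gt1} that the power-saving method there has no evident extension to them. We prove the following.

\begin{theorem}\label{MT3}
For every $\ell\ge2$ there is a constant $C(\ell)$ such that all but $O_\ell(N^{1/6})$ even integers $m\le N$ can be written as $m=p_1+p_2$, where each of the intervals $[p_i-C(\ell),p_i+C(\ell)]$ contains at least $\ell$ primes.
\end{theorem}

\section{Proof methods and limitations}

\subsection{Dilating the exceptional set}

As in \cite{gt1}, we replace a sieve-weighted prime by a nonnegative model, so that a lower bound sieve can then be applied to the other summand. The task is to make this replacement for all but very few $m$.

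Suppose that it fails on a set $\mathcal E$ of size $H$. Then the Fourier transform of the error has much of its $L^2$ mass where an exponential sum over $\mathcal E$ is large. The usual argument uses only the measure of this set of frequencies, together with a pointwise or fourth moment bound. We use its arithmetic structure instead.

Consider a bilinear sum $\sum\alpha(a)\beta(b)e(ab\xi)$ with $a\asymp A$ and $A<H$. A nonzero difference of two elements of $\mathcal E$ has few divisors. As a result, applying the triangle inequality to the sum over $a$ loses almost nothing on average over the relevant frequencies. This forces $\wh\beta(a\xi)$ to be large for many $a$ at once. We deduce that there are about $H/A$ integers $h$ for which $\|h\xi\|$ is often as small as $1/A$.

By sampling frequencies at random we place these integers in a Bohr set. If that Bohr set has two short generators, we obtain a set of shifts much larger than $\mathcal E$ and start again. Otherwise the shifts form a long arithmetic progression, and Dirichlet characters apply. A sieve weight of level $D$ can be carried through the whole argument if $D^2<A<H/D$. This gives a level of distribution for the primes in Goldbach representations outside a very small exceptional set. For almost all $m$, such levels are studied by Akeno \cite{akeno}.

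\subsection{Sources of the ideas}

Counting divisors of differences is the idea behind Gallagher's larger sieve \cite{gal}. The principle that frequencies compatible with many dilations must be structured comes from the work of Matom\"aki, Radziwi\l\l{} and Tao \cite{mrt} and Walsh \cite{walsh}, although we implement it differently. The sampling is dependent random choice \cite{fs}, and the geometry of Bohr sets is standard \cite{tv}. For a progression we bound a short factor pointwise and the remaining factor in mean square, as in \cite{mr}. Our minorant for the primes modifies those of Duke, Friedlander and Iwaniec \cite{dfi} and Ford and Maynard \cite{fm}.

\subsection{Limitations}

We do not reach two Chen primes with these exponents. Chen's sieve needs a level near $N^{1/2}$, whereas our level is below $N^{1/10}$ when $H<N^{1/2}$. Nor do we reach $O(N^\varepsilon)$ exceptions. Our Type II estimate needs a factor shorter than $H$, and Type I and Type II information cannot detect primes once the Type II range is too short \cite[Theorem 2.1]{fm}. We have not computed the constant $k$ in Theorem \ref{MT1}.

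\section{Notation}

\subsection{General notation}

Throughout, $N$ is large and
\[
L=\log N,\qquad I=(N/8,N],\qquad z=e^{\sqrt L},\qquad V=\prod_{p\le z}(1-1/p)\asymp L^{-1/2}.
\]
The constant $B$ is fixed but arbitrarily large, $\varepsilon>0$ is fixed and small, and $c>0$ may change from line to line. A quantity is \emph{negligible} if it is $O_B(L^{-B})$ for every $B$. We write $X\lesssim Y$ for $|X|\le N^{o(1)}Y$, and $n\sim Y$ for $Y<n\le2Y$.

Let $\rho(n,y)$ be the indicator of the integers with no prime factor $\le y$, and put $\rho(n)=\rho(n,z)$. The least and greatest prime factors of $n$ are $P^-(n)$ and $P^+(n)$. Additive and Dirichlet convolution are denoted by $*$ and $\star$, and $\wh f(\xi)=\sum_nf(n)e(n\xi)$. The minor arcs $\mm(Q)$ consist of the $\xi\in\RR/\ZZ$ at distance more than $Q/N$ from every fraction with denominator at most $Q$.

\subsection{$L$-functions}

\begin{theorem}[OpenAI \cite{oai}]\label{QRH}
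No Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.
\end{theorem}

By the Borel--Carath\'eodory and three circles theorems, it follows that $L(s,\chi)^{\pm1}$ and $L'(s,\chi)/L(s,\chi)$ are $\ll(q(1+|s|))^\varepsilon$ for $\chi\bmod q$ and $\operatorname{Re}s\ge 7/8+\varepsilon$, away from the pole. Let $q,|t|\le N^{O(1)}$, and let $J\subset[2,Y]$ be an interval with $Y\le N$. Perron's formula gives
\begin{equation}\label{charsum}
\sum_{n\in J}\gamma(n)\chi(n)n^{it}=1_{\chi=\chi_0}\int_Jw(x)x^{it}\,dx+O(Y^{7/8}N^{o(1)})
\end{equation}
for $\gamma=1,\mu,1_\PP$, with $w(x)=\varphi(q)/q$, $0$, $1/\log x$, respectively.

\subsection{Sieves}

Fix an admissible tuple $\cH\subset\ZZ$ containing $0$, and put
\[
\Pi(n)=\prod_{h\in\cH}(n+h),\qquad R(n)=\rho(\Pi(n)).
\]
Implied constants may depend on $\cH$.

\begin{definition}
A \emph{sieve of level $D$} is a real function
\[
\omega(n)=\sum_{d\le D}\ \sum_{\substack{r\bmod d\\ d\mid\Pi(r)}}\lambda(d,r)1_{n\equiv r\,(d)},\qquad \sum_r|\lambda(d,r)|\ll\tau(d)^{O(1)}.
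\]
Its mean value is $\cV(\omega)=\sum_{d,r}\lambda(d,r)/d$. The sieve is \emph{reduced} if only classes with $(r,d)=1$ occur. It is a \emph{main sieve} if only moduli with $\rho(d)=1$ occur.
\end{definition}

A product of sieves is a sieve, and the levels multiply. Since $\omega(n)\ll\tau(\Pi(n))^{O(1)}$, a sieve is $\lesssim1$ on $I$, and each fixed power of $|\omega|$ has mean $L^{O(1)}$ there.

We use two standard facts from \cite[Chapters 6 and 12]{fi}. The first is the fundamental lemma, combined with the Cauchy--Schwarz inequality.

\begin{lemma}[Pre-sieve]\label{FL}
There is a sieve $R^+\ge R$ of level $N^\varepsilon$, with $z$-smooth moduli, such that $(R^+-R)^4$ has negligible mean, both on $I$ and over a period.
\end{lemma}

\begin{lemma}[Linear sieve]\label{LS}
Let $N^\varepsilon\le y,D\le N$ and $s=\log D/\log y$. There are main sieves $\omega^\pm(n)=\sum_{d\mid n}\lambda_d^\pm$ of level $D$, with $|\lambda^\pm_d|\le1$ and $y$-smooth moduli, that majorise and minorise the indicator of the integers with no prime factor in $(z,y]$. They satisfy
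\[
(\mathsf f(s)+o(1))\frac{\log z}{\log y}\le\cV(\omega^-)\le\cV(\omega^+)\le(\mathsf F(s)+o(1))\frac{\log z}{\log y}.
\]
Here $\mathsf F(s)=2e^\gamma/s$ for $s\le3$, $\mathsf f(4)=\frac12e^\gamma\log3$, and both functions are $1+O(e^{-s})$ for $s\ge1$.
\end{lemma}

\section{Key Propositions}

In the three statements below, $J\subset I$ is an interval and $g\colon\ZZ\to\RR$ is any function with $\|g\|_2^2\ll NL^{O(1)}$. The exceptional sets may depend on all the data. The first proposition contains our Type I information.

\begin{keyprop}[Removing a main sieve]\label{KP1}
Let $N^\varepsilon\le H\le N$, and let $\omega$ be a main sieve of level $N^{-\varepsilon}(NH)^{1/2}$. For all but $O(H)$ integers $m\le N$,
\[
(R\omega1_J)*g(m)=\cV(\omega)\,(R1_J)*g(m)+O(NL^{-B}).
\]
\end{keyprop}

The second is a Bombieri--Vinogradov theorem for all but very few shifts.

\begin{keyprop}[Transferring sifted primes]\label{KP2}
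Let $\omega$ be a reduced main sieve of level $D\le N^{1/10}$, and let $H=N^\varepsilon D\max\{N^{1/3},D^4\}$. For all but $O(H)$ integers $m\le N$,
\[
(\Lambda R\omega1_J)*g(m)=V^{-1}\cV(\omega)\,(R1_J)*g(m)+O(NL^{-B}).
\]
\end{keyprop}

The third gives up the asymptotic formula in return for fewer exceptions.

\begin{keyprop}[Bounds of the right order]\label{KP3}
There are absolute constants $\delta_0,c_0,C_0>0$ with the following property. Let $\omega\ge0$ be a reduced main sieve of level $N^{\delta_0}$, let $g\ge0$, and put
\[
M(m)=\frac{\cV(\omega)}{VL}(R1_J)*g(m).
\]
For all but $O(N^{1/6})$ integers $m\le N$,
\[
c_0M(m)-O(NL^{-B})\le(1_\PP R\omega1_J)*g(m)\le C_0M(m)+O(NL^{-B}).
\]
\end{keyprop}

\part{Sieves and transference}

\section{Proofs of Theorems \ref{MT1} and \ref{MT2} assuming the Key Propositions}

By dyadic summation, it suffices in all three theorems to consider $m\in(N/2,N]$. In this section $\cH=\{0,2\}$, $J=(N/8,N/4]$, and $g$ is the indicator of the Chen primes up to $N$.

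\subsection{Chen primes against the model}

\begin{lemma}\label{chenmodel}
For every $m\in(N/2,N]$ with $m\equiv4\pmod6$ we have $(R1_J)*g(m)\gg NL^{-3}$.
\end{lemma}

\begin{proof}
We use Chen's sieve in the form of \cite[Lemma 7.2]{gt1}, with $P=z$ and with the pre-sieve replaced by $\rho$. It states that, for $x+2\le N$,
\begin{equation}\label{chen}
\Lambda(x)1_{\PP_2}(x+2)\ge\Lambda(x)\rho(x+2)\omega^-(x+2)-\Lambda_3(x+2)\rho(x)\omega^+(x)-r(x).
\end{equation}
Here $|r|$ has negligible mean. The function $\Lambda_3$ is Chen's logarithmically weighted count of certain products of three primes, each at least $N^{1/10}$. It satisfies the Bombieri--Vinogradov theorem, and it has mean $c_3+o(1)$ on subintervals of $I$ of length $\gg N$, for a constant $c_3$. The $\omega^\pm$ are divisor sums over moduli $d\le N^{1/2-\varepsilon}$ with $\rho(d)=1$. The sieve $\omega^+$ is a linear upper bound sieve, and
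\[
\cV(\omega^+)\ll L^{-1/2},\qquad \cV(\omega^-)-c_3\cV(\omega^+)\gg L^{-1/2}.
\]

Multiply \eqref{chen} by $R(m-x)$ and sum over $x\in m-J$. In both main terms, the primes up to $z$ are being sifted from $x(x+2)(m-x)(m-x+2)$. Let $v(p)\le4$ be the number of roots of this polynomial modulo $p$. Then $v(2)=1$ and $v(3)=2$. The fundamental lemma and the Bombieri--Vinogradov theorem show that the right-hand side sums to
\[
|J|\big(\cV(\omega^-)-(c_3+o(1))\cV(\omega^+)\big)\prod_{p\le z}\frac{p-v(p)}{p-1}+O(NL^{-B})\gg NL^{-2}.
\]
The lemma follows on removing prime powers and the logarithmic weight.
\end{proof}

\subsection{The main proofs}

\begin{proof}[Proof of Theorem \ref{MT1}]
Take the sieves $\omega^\pm$ of Lemma \ref{LS} with $y=N^{1/k}$ and $D=N^{\delta_0}$, evaluated at $n+2$. Write $\omega^-=\omega^+-(\omega^+-\omega^-)$. Apply the lower bound of Key Proposition \ref{KP3} to $\omega^+$ and the upper bound to $\omega^+-\omega^-$. For all but $O(N^{1/6})$ values of $m$ we obtain
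\[
(1_\PP R\omega^-1_J)*g(m)\ge\big(c_0-O(e^{-\delta_0k})\big)\frac{\cV(\omega^+)}{VL}(R1_J)*g(m)-O(NL^{-B}).
\]
If $k$ is a large constant, this is positive by Lemma \ref{chenmodel}. Hence $m$ is the sum of a Chen prime and a prime $p$ with $P^-(p+2)>N^{1/k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT2}]
We use Richert's weights \cite{rich}. Put $u=k-0.3$, $Y=N^{1/u}$, $y=Y^{1/4}$ and $D=YN^\varepsilon$. Let $\omega^-$ and $\omega_p^+$ be as in Lemma \ref{LS}, with levels $D$ and $D/p$, and set
\[
\omega(n)=\omega^-(n+2)-\frac1{1.3}\sum_{\substack{y<p\le Y\\ p\mid n+2}}\Big(1-\frac{\log p}{\log Y}\Big)\omega_p^+(n+2).
\]
This is a reduced main sieve of level $D$, and
\[
\cV(\omega)\frac{\log y}{\log z}+o(1)\ge \mathsf f(4)-\frac1{1.3}\int_{1/4}^1\mathsf F(4-4t)\frac{1-t}t\,dt=\frac{e^\gamma}2\Big(\log3-\frac{\log4}{1.3}\Big)>0.
\]

Suppose that $n\in J$, that $R(n)\omega(n)>0$, and that $p^2\nmid n+2$ for all $p>y$. Then $\rho(n+2,y)=1$. The number of prime factors of $n+2$ is therefore at most
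\[
u+\sum_{\substack{y<p\le Y\\ p\mid n+2}}\Big(1-\frac{\log p}{\log Y}\Big)<u+1.3=k+1.
\]

For small $\varepsilon$ we have $D\le N^{1/10}$ and $N^\varepsilon D\max\{N^{1/3},D^4\}\le N^{\theta_k}$. Key Proposition \ref{KP2} and Lemma \ref{chenmodel} now give $(\Lambda R\omega1_J)*g(m)\gg NL^{-3}$, with $O(N^{\theta_k})$ exceptions. Higher prime powers $n$, and those $n$ with $p^2\mid n+2$ for some $p>y$, contribute $O(N^{1-c})$. The theorem follows.
\end{proof}

\section{Bounded clusters -- Proof of Theorem \ref{MT3}}

Let $k$ be large in terms of $\ell$, and let $h_j=j\prod_{p\le2k}p$ for $1\le j\le k$. We write $m=a+b$ and look for an $i$ such that $a+h_i$ and $b-h_i$ are both prime. The point of this arrangement is that the local factors are the same for every $i$.

\subsection{The weights}

Let $G$ be a smooth, symmetric, compactly supported function on $\RR^k$ that vanishes when all $t_j\ge0$ and $\sum t_j\ge1$. Put
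\[
I_G=\int_{\RR_+^k}(\partial_1\cdots\partial_kG)^2,\qquad J_G=\int_{\RR_+^{k-1}}(\partial_2\cdots\partial_kG(0,t_2,\dots,t_k))^2.
\]
By Maynard \cite[Proposition 4.3]{may}, we can choose $G$ with $kJ_G/I_G\ge\frac12\log k$. With $Y=N^{\delta_0/2}$, define
\[
w(a)=\Big(\sum_{\substack{d_j\mid a+h_j\\ \rho(d_j)=1}}\mu(d_1)\cdots\mu(d_k)\,G\Big(\frac{\log d_1}{\log Y},\dots,\frac{\log d_k}{\log Y}\Big)\Big)^2,
\]
and let $w_i$ be the same expression restricted to $d_i=1$. Then $w(a)=w_i(a)$ whenever $a+h_i\in I$ is prime. As functions of $a+h_i$, both are main sieves of level $N^{\delta_0}$ for the tuple $\{h_j-h_i\}$, and $w_i$ is reduced. Their means are
\begin{equation}\label{maynard}
\cV(w)=\frac{I_G+o(1)}{(V\log Y)^{k}},\qquad \cV(w_i)=\frac{J_G+o(1)}{(V\log Y)^{k-1}}.
\end{equation}

This is the computation of \cite[Lemma 4.1]{poly}, which applies with our $z$ as follows. Fourier inversion expresses $\cV(w)$ as the integral, against a rapidly decaying function of $(\tau_j,\tau_j')_j$, of
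\[
\prod_{p>z}\Big(1-\frac1p\sum_j\big(p^{-s_j}+p^{-s_j'}-p^{-s_j-s_j'}\big)\Big),\qquad s_j=\frac{1+i\tau_j}{\log Y},\quad s_j'=\frac{1+i\tau_j'}{\log Y}.
\]
The product is always $\ll L^{O(1)}$. If all $|\tau_j|,|\tau_j'|\le L^{1/4}$, then $s_j\log z$ and $s'_j\log z$ are $o(1)$, so the product is $(1+o(1))V^{-k}\prod_js_js_j'/(s_j+s_j')$. Integrating gives the first formula, and the second is proved in the same way.

Put $v=\cV(w)$ and $v'=\cV(w_i)/(VL)$. By \eqref{maynard},
\begin{equation}\label{ratio}
kv'\ge\tfrac15\delta_0(\log k)v,\qquad v,v'\gg L^{-k}.
\end{equation}

\subsection{Counting representations}

With $J=(N/7,6N/7]$, let
\[
R_1(a)=1_J(a)\prod_j\rho(a+h_j),\qquad P_i(a)=R_1(a)w(a)1_\PP(a+h_i).
\]
Let $S(a)$ be the indicator that fewer than $\ell$ of the $a+h_j$ are prime. Define $R_2,P_i',S'$ in the same way, with $-h_j$ in place of $h_j$. For even $m\in(N/2,N]$ the forms $a+h_j$ and $m-a-h_j$ are jointly admissible. The fundamental lemma therefore gives $r:=R_1*R_2(m)\gg NL^{-k}$.

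We now apply the Key Propositions $O(k)$ times, discarding $O(N^{1/6})$ values of $m$ and suppressing errors $O(NL^{-B})$. Two applications of the lower bound in Key Proposition \ref{KP3} give
\[
P_i*P_i'(m)\ge c_0v'\,R_1*P_i'(m)\ge c_0^2v'^2r.
\]
We have $\sum_iP_iS\le\ell R_1w$. So the upper bound in Key Proposition \ref{KP3}, followed by Key Proposition \ref{KP1}, gives
\[
\sum_i(P_iS)*P_i'(m)\le C_0v'\sum_i(P_iS)*R_2(m)\le C_0\ell v'(R_1w)*R_2(m)=C_0\ell vv'r.
\]
The same bound holds for $\sum_iP_i*(P_i'S')(m)$. Hence
\[
\sum_i\big(P_i(1-S)\big)*\big(P_i'(1-S')\big)(m)\ge v'r\,(c_0^2kv'-2C_0\ell v)-O(NL^{-B}).
\]
By \eqref{ratio} this is positive once $\log k$ is a large enough multiple of $\ell$. This proves Theorem \ref{MT3} with $C(\ell)=h_k$. \qed

\part{Type I and Type II estimates for arbitrary sets of shifts}

\section{Type I sums -- Proof of Key Proposition \ref{KP1}}

\subsection{Reduction to a seminorm}

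Let $\cM(H)$ be the set of $\nu\colon\ZZ\to\mathbb C$ supported on $[-N^2,N^2]$ with $\|\nu\|_1\le1$ and $\|\nu\|_\infty\le1/H$. Define
\[
\|F\|_H^2=\sup_{\nu\in\cM(H)}\frac1N\int_0^1|\wh F\wh\nu|^2,\qquad \|F\|_{H,Q}^2=\sup_{\nu\in\cM(H)}\frac1N\int_{\mm(Q)}|\wh F\wh\nu|^2.
\]
Both seminorms are at most $N^{-1/2}\|F\|_2$. We write $F_1\approx_HF_2$ if $\|F_1-F_2\|_H$ is negligible.

\begin{lemma}\label{except}
Suppose that $F\approx_H0$, and let $J$ and $g$ be as in the Key Propositions. Then $(F1_J)*g(m)\ll NL^{-B}$ for all but at most $H$ integers $m\le N$.
\end{lemma}

\begin{proof}
The class $\cM(H)$ is closed under modulation and $\int|\wh{1_J}|\ll L$, so $\|F1_J\|_H\ll L\|F\|_H$. Let $\mathcal E\subset[1,N]$ have at least $H$ elements. Choose $\nu$ of modulus $1/|\mathcal E|$ on $-\mathcal E$, with suitable signs. Then
\[
\frac1{|\mathcal E|}\sum_{m\in\mathcal E}|(F1_J)*g(m)|=(F1_J)*\nu*g(0)\le N^{1/2}\|F1_J\|_H\|g\|_2=o(NL^{-B}).\qedhere
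\]
\end{proof}

For $\nu\in\cM(H)$ we always write $|\wh\nu|^2=\wh K$. Then $K$ is supported on $[-2N^2,2N^2]$, with $\|K\|_1\le1$ and $\|K\|_\infty\le1/H$. By orthogonality,
\begin{equation}\label{coset}
\sum_{j\bmod q}\wh K(y+j/q)\le q\sum_{q\mid h}|K(h)|.
\end{equation}
For any fixed $C$ and any $Y\le N$, separating the term $h=0$ gives
\begin{align}
\sum_{q\sim Y}\frac{\tau(q)^C}q\sum_{q\mid h}|K(h)|&\lesssim\frac1H+\frac1Y,\label{div1}\\
\sum_{q\le N,\ P^+(q)>z}\frac{\tau(q)^C}q\sum_{q\mid h}|K(h)|&\ll L^{O(1)}\Big(\frac1H+\frac1z\Big).\label{div2}
\end{align}
For $h\neq0$ we used the divisor bound in \eqref{div1}, and $\sum_{p\mid h,\,p>z}1/p\ll L/z$ in \eqref{div2}.

\subsection{Periodic functions}

\begin{lemma}[Type I estimate]\label{typeI}
Let $N^\varepsilon\le H\le N$, and let $J$ be an interval of length $O(N)$. Let
\[
T(n)=\sum_{q\in\mathcal Q}\ \sum_{\substack{j\bmod q\\(j,q)=1}}c(j/q)e(jn/q),\qquad c(j/q)\ll\frac{(L\tau(q))^{O(1)}}q,
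\]
where every $q\in\mathcal Q$ is at most $N^{-\varepsilon}(NH)^{1/2}$.
\begin{enumerate}
\item[(i)] For $Q=N^\varepsilon$ we have $\|T1_J\|_{H,Q}\ll N^{-c}$.
\item[(ii)] If $P^+(q)>z$ for all $q\in\mathcal Q$, then $T1_J\approx_H0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_Y$ be the part of $T$ with $q\sim Y$, and put $W(y)=\min\{N,\|y\|^{-1}\}$. The fractions that occur are $(2Y)^{-2}$-separated, so $\sum_{j/q}W(\xi+j/q)\ll(N+Y^2)L$. By Cauchy--Schwarz,
\[
|\wh{T_Y1_J}(\xi)|^2\ll(N+Y^2)L\sum_{j/q}|c(j/q)|^2W(\xi+j/q).
\]
Integrating against $\wh K$ and using \eqref{coset}, we find
\[
\frac1N\int|\wh{T_Y1_J}|^2\wh K\ll L^{O(1)}\Big(1+\frac{Y^2}N\Big)\sum_{q\in\mathcal Q,\ q\sim Y}\frac{\tau(q)^{O(1)}}q\sum_{q\mid h}|K(h)|.
\]
For $Y\ge N^{\varepsilon/10}$ this is $O(N^{-c})$ by \eqref{div1}. For smaller $Y$ we use \eqref{div2} in case (ii). In case (i), the $L^2$ norm of $\wh{T_Y1_J}$ on $\mm(Q)$ is $\lesssim Y(N/Q)^{1/2}$ by the triangle inequality, which suffices.
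\end{proof}

A function $\sum_{d,r}\lambda(d,r)1_{n\equiv r\,(d)}$ has $|c(j/q)|\le\sum_{q\mid d}\sum_r|\lambda(d,r)|/d$. Thus the coefficient bound in the lemma holds for every sieve.

\begin{proof}[Proof of Key Proposition \ref{KP1}]
Take $R^+$ of level $N^{\varepsilon/2}$. In the Fourier expansion of $R^+\omega$, the terms with $z$-smooth denominators add up to $\cV(\omega)R^+$. Lemmas \ref{FL} and \ref{typeI}(ii) therefore give
\begin{equation}\label{kp1}
R\omega1_I\approx_H\cV(\omega)R1_I.
\end{equation}
Now apply Lemma \ref{except}.
\end{proof}

\section{Type II sums along a progression}

Call a sequence \emph{basic of size $A_1$} if it is the restriction of $1$, $\mu$ or $1_\PP$ to a subinterval of $[A_1,2A_1]$. This section and the next prove the following result.

\begin{prop}[Type II estimate]\label{typeII}
Let $Q=N^\varepsilon$. Let $\alpha_1$ be basic of size $A_1\ge Q$. Let $\alpha_2,\beta\lesssim1$ be supported on integers of size $\asymp A/A_1$ and $\asymp N/A$, respectively, and put $\alpha=\alpha_1\star\alpha_2$. Let $\omega$ be a reduced sieve of level $D$, and suppose that
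\[
QD^2\le A\le N^{1/2},\qquad QAD\le H.
\]
Then $F=(\alpha\star\beta)\omega$ satisfies $\|F\|_{H,Q}\ll N^{-c}$ for some $c=c(\varepsilon)>0$.
\end{prop}

After division by $N^{o(1)}$, the sieve $\omega$ is a convex combination of sieves
\begin{equation}\label{oneclass}
\sum_{d\le D}\lambda_d1_{n\equiv r_d\,(d)},\qquad|\lambda_d|\le1,\quad(r_d,d)=1.
\end{equation}
We may therefore assume that $\omega$ has this form.

Put $\Omega(q,s)=\{\xi:\|q\xi\|\le s\}$. This is where the exponential sum over a progression of difference $q$ and length $1/s$ is large. We first show that $\wh F$ cannot concentrate on such a set.

\subsection{Diagonalising the dilations}\label{diag}

Let $s\le1/2$. To $f\in L^2(\RR/\ZZ)$ attach the function
\[
\Phi(j,y)=f(j/q+y)1_{|y|\le s/q}\quad\text{on }\ZZ/q\ZZ\times\RR.
\]
Then $\|\Phi\|_2^2=\int_{\Omega(q,s)}|f|^2$, and $f(a\xi)=\Phi(aj,ay)$ if $\xi=j/q+y$ with $|y|\le s/(aq)$.

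The group $(\ZZ/q\ZZ)^\times\times\RR_{>0}$ acts by $\Phi\mapsto\Phi(vj,xy)$. Decompose according to the characters $\psi\bmod q$, and take the Mellin transform on each half-line. The element $(v,x)$ then becomes multiplication by $\psi(v)x^{-1/2+it}$. So the operator $\Phi\mapsto\sum_{(a,q)=1}\gamma(a)\Phi(aj,ay)$ is unitarily equivalent to multiplication by its \emph{symbol}
\[
\sum_a\gamma(a)\psi(a)a^{-1/2+it}.
\]

For general $a$ we write $a=a_1a_2$ with $a_1\mid q^\infty$ and $(a_2,q)=1$. If $q\le N^{O(1)}$, then Rankin's trick shows that there are $\lesssim1$ possible values $a_1\le N$. We may therefore treat each $a_1$ separately.

\subsection{The estimate without a sieve}

\begin{lemma}\label{nosieve}
Let $\alpha_1$ be basic of size $A_1\ge N^\varepsilon$, and let $\gamma\lesssim1$ be supported on $b\asymp N/A_1$. Let $k,q\le N^3$ and $f(n)=(\alpha_1\star\gamma)(n)1_{(n,k)=1}$. For any $Q'\ge1$,
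\[
\int_{\Omega(q,1/(4A_1))\cap\mm(Q')}|\wh f|^2\lesssim N\big(A_1^{-1/4}+1/Q'\big).
\]
\end{lemma}

\begin{proof}
Restrict both $\alpha_1$ and $\gamma$ to integers coprime to $k$, and fix $a_1\mid q^\infty$. Let $\Phi$ be attached to $\theta\mapsto\wh\gamma(a_1\theta)$ with $s=1/2$, so that $\|\Phi\|_2^2\lesssim N/A_1$. We must estimate
\[
\sum_{(a_2,q)=1}\alpha_1(a_1a_2)\Phi(a_2j,a_2y).
\]
The symbol is trivially $\ll(A_1/a_1)^{1/2}$, which is enough if $a_1>A_1^{1/4}$.

For $a_1\le A_1^{1/4}$, apply \eqref{charsum} to the modulus $kq$, with partial summation. Let $C$ be a large constant. For $|t|\le N^C$ the symbol is
\[
1_{\psi=\psi_0}\int_{J'}w(x)x^{-1/2+it}\,dx+O(A_1^{3/8}N^{o(1)}),
\]
where $J'\subset[A_1/a_1,2A_1/a_1]$ is an interval and $w$ is bounded and monotone. The error term contributes $\lesssim NA_1^{-1/4}$. The range $|t|>N^C$ contributes $O(1)$, because $\Phi(j,\cdot)$ has total variation $N^{O(1)}$ and hence Mellin transform $\ll N^{O(1)}/|t|$.

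The main term is the symbol of the operator that sends $\Phi$ to
\[
\frac1{\varphi(q)}\sum_{\substack{v\bmod q\\(v,q)=1}}\int_{J'}w(x)\Phi(vj,xy)\,dx=\sum_b\gamma(b)\frac{c_{q_1}(a_1b)}{\varphi(q_1)}\int_{J'}w(x)e(a_1bxy)\,dx.
\]
Here $j/q+y\in\Omega(q,1/(4A_1))$, $q_1$ is the reduced denominator of $j/q$, and $c_{q_1}$ is Ramanujan's sum. We have $|c_{q_1}(a_1b)|\le a_1(b,q_1)$, and the integral is $\ll a_1^{-1}\min\{A_1,(b|y|)^{-1}\}$. So the expression is $\lesssim q_1^{-1}\min\{N,|y|^{-1}\}$. On $\mm(Q')$, either $q_1>Q'$ or $|y|>Q'/N$. Squaring, integrating over $y$, and summing over the $\varphi(q_1)$ fractions for each $q_1\mid q$ gives $\lesssim N/Q'$.
\end{proof}

\subsection{Inserting the sieve}

\begin{lemma}\label{rankone}
Let $F$ be as in Proposition \ref{typeII}, and let $1\le q\le N^2$. Then
\[
\int_{\Omega(q,\,Q^{-1/2}/A)\cap\mm(Q)}|\wh F|^2\lesssim NQ^{-1/20}.
\]
\end{lemma}

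\begin{proof}
Expand \eqref{oneclass} in characters and pass to primitive ones. This gives
\[
F(n)=\sum_{k\le D}\ \sum_{r\le D/k}\ \sideset{}{^*}\sum_{\chi\bmod r}c_{k,\chi}\,\chi(n)(\alpha\star\beta)(n)1_{(n,k)=1},\qquad c_{k,\chi}\lesssim\frac1{kr}.
\]
As $\sum_{k\le D}1/k\ll L$, we may fix $k$ and restrict $\alpha$ and $\beta$ to integers coprime to $k$. Put $Y_0=Q^{1/20}$.

Suppose first that $r\le Y_0$. Then $\chi$ is a combination of at most $r$ additive characters modulo $r$, with coefficients of size at most $1$. A shift by $j/r$ moves our domain into $\Omega(qr,1/(4A_1))\cap\mm(Q/Y_0)$. By Lemma \ref{nosieve} with $\gamma=\alpha_2\star\beta$, these conductors contribute
\[
\lesssim Y_0^4N(Q^{-1/4}+Y_0/Q)\ll NQ^{-1/20}.
\]

Now consider $r\sim Y$ with $Y_0\le Y\le D$, and fix $a_1\mid q^\infty$. Let $s=CQ^{-1/2}$ for a large constant $C$. Let $\Phi_\chi$ be attached to $\theta\mapsto\wh{\beta\chi}(a_1\theta)$ with parameter $s/a_1$, so that
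\[
\|\Phi_\chi\|_2^2\le\int_{\Omega(q,s)}|\wh{\beta\chi}|^2.
\]
For every $\psi$ and $t$, the large sieve gives
\[
\sum_{r\sim Y}\ \sideset{}{^*}\sum_{\chi\bmod r}\Big|\sum_{a_2}\alpha(a_1a_2)\chi\psi(a_2)a_2^{-1/2+it}\Big|^2\lesssim A+Y^2\ll A.
\]
Apply Cauchy--Schwarz over $\chi$ for each $(\psi,t)$. The contribution of these conductors is then
\begin{equation}\label{largecond}
\lesssim\frac A{Y^2}\sum_{r\sim Y}\ \sideset{}{^*}\sum_{\chi\bmod r}\int_{\Omega(q,s)}|\wh{\beta\chi}|^2.
\end{equation}

Majorise the indicator of $\Omega(q,s)$ by a Fej\'er kernel in $q\theta$. For $h\ne0$ we have
\[
\sum_{r\sim Y}\Big|\sideset{}{^*}\sum_{\chi\bmod r}\chi(b)\overline\chi(b+h)\Big|\le\sum_{r\sim Y}(r,h)\ll Y\tau(|h|).
\]
Hence the double sum in \eqref{largecond} is $\lesssim(N/A)(sY^2+Y)$. So \eqref{largecond} is $\lesssim N(Q^{-1/2}+1/Y_0)$, as required.
\end{proof}

\section{From arbitrary sets to progressions -- Proof of Proposition \ref{typeII}}

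Suppose that the proposition fails for every $c>0$. Then there are a sequence $N\to\infty$ and corresponding data for which the measure
\[
d\sigma=N^{-1}|\wh F|^21_{\mm(Q)}\,d\xi
\]
satisfies
\begin{equation}\label{conc}
\int|\wh\nu|^2\,d\sigma\gtrsim1\quad\text{for some }\nu\in\cM(H).
\end{equation}
The total mass of $\sigma$ is $\lesssim1$. In this section the asymptotic notation refers to this sequence, and we pass to subsequences freely.

\subsection{Invariance under dilations}

\begin{lemma}\label{dilate}
Suppose that \eqref{conc} holds with $H\ge QAD$. Then there is $t=N^{o(1)}D/A$ such that $\gtrsim H/A$ integers $h$ satisfy, uniformly,
\begin{equation}\label{good}
0<|h|\le tN^2,\qquad\sigma(\{\xi:\|h\xi\|\le t\})\gtrsim1.
\end{equation}
\end{lemma}

\begin{proof}
Below, $d\le D$, and $a,a'$ are coprime to $d$ and run over a fixed interval of integers $\asymp A$ that contains the support of $\alpha$. Put $\beta_{a,d}(b)=\beta(b)1_{ab\equiv r_d\,(d)}$. Then
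\[
\wh F(\xi)=\sum_{d,a}\lambda_d\alpha(a)\wh\beta_{a,d}(a\xi).
\]
The function $|\wh\beta_{a,d}|$ has period $1/d$ and depends only on $a\bmod d$. Also $\|\beta_{a,d}\|_2^2\lesssim N/(Ad)$.

Define
\[
M_{a,d}(\theta)=\sum_{a'\equiv a\,(d)}\ \sum_{q\in\ZZ}K(a'dq)e(dq\theta).
\]
The inner sum is the average of $\wh K$ over the solutions $\xi$ of $a'd\xi\equiv d\theta\pmod 1$, so $M_{a,d}\ge0$. For every bounded $f$ of period $1/d$, comparing Fourier coefficients gives
\begin{equation}\label{fold}
\sum_{a'\equiv a\,(d)}\int f(a'\xi)\wh K(\xi)\,d\xi=\int f(\theta)M_{a,d}(\theta)\,d\theta.
\end{equation}
The divisor bound gives
\begin{equation}\label{mass}
\sum_{d,a'}|K(0)|\ll\frac{AD}H\le\frac1Q,\qquad\sum_{d,a'}\sum_{q\ne0}|K(a'dq)|\lesssim1.
\end{equation}

Let $\eta>0$ and $\Theta_{a,d}=\{\theta:M_{a,d}(\theta)\ge\eta/d^2\}$. This set has period $1/d$. Write $\wh F=F_1+F_2$, where $F_1(\xi)$ collects the pairs $(d,a)$ with $a\xi\in\Theta_{a,d}$. Split
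\[
A\sum_{d,a}d\,|\wh\beta_{a,d}(a\xi)|^2=S_1(\xi)+S_2(\xi)
\]
in the same way. By Cauchy--Schwarz,
\[
|F_2|^2\lesssim S_2,\qquad|F_1|^2\lesssim PS_1,\qquad\text{where }P(\xi)=\frac1A\sum_{d,a}\frac{1_{\Theta_{a,d}}(a\xi)}d.
\]
By \eqref{fold} and \eqref{mass},
\begin{align*}
\int S_2\wh K&\le A\sum_dd\cdot\frac\eta{d^2}\|\beta\|_2^2\lesssim\eta N,\\
\int S_1\wh K&\lesssim N\sum_{d,a'}\sum_q|K(a'dq)|\lesssim N.
\end{align*}
So the set where $P<\eta$ contributes $\lesssim\eta$ to \eqref{conc}. Since $\wh K\le1$, we can choose $\eta=N^{-o(1)}$ such that $\sigma(\{P\ge\eta\})\gtrsim1$.

Next we use $1_{\Theta_{a,d}}\le d^2M_{a,d}/\eta$, which gives
\[
\eta P(\xi)\le\sum_{d,a'}\sum_qK(a'dq)\,\frac dA\sum_{a\equiv a'\,(d)}e(adq\xi)\ll\sum_{d,a'}\sum_q|K(a'dq)|\min\Big\{1,\frac D{A\|d^2q\xi\|}\Big\}.
\]
By \eqref{mass}, the terms with $q=0$ contribute $o(\eta^2)$. So do the terms with $\|d^2q\xi\|>t$, if the factor $N^{o(1)}$ in $t$ is large enough. Integrating over $\{P\ge\eta\}$, we obtain
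\[
\sum_{h\ne0}W(h)\,\sigma(\{\|h\xi\|\le t\})\gtrsim1,\qquad W(h)=\sum_{d^2q=h}\ \sum_{a'}|K(a'dq)|.
\]
The weight $W$ is supported on $|h|\ll DN^2/A$. It satisfies $\sum_{h\neq0}W(h)\lesssim1$ and $W(h)\lesssim A/H$. The lemma follows.
\end{proof}

\subsection{A random Bohr set}

The next lemma uses nothing about $\sigma$ except that its total mass is $\lesssim1$.

\begin{lemma}\label{bohr}
Let $t\le t'\le1/4$, where $t'\ge N^{-2}$ is a power of $2$. Suppose that \eqref{good} holds for $M\ge N^c$ integers $h$. Then one of the following holds.
\begin{enumerate}
\item[(i)] There are $1\le q\le N^2$ and $s\lesssim t/M$ with $\sigma(\Omega(q,s))\gtrsim1$.
\item[(ii)] Condition \eqref{good} holds with $t'$ in place of $t$ for $\gtrsim M(t'/t)^2$ integers $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalise $\sigma$ to be a probability measure, and let $\delta=N^{-o(1)}$ be the lower bound in \eqref{good}. Let $k\to\infty$ so slowly that $\delta^{-k}$, and the constants depending on $k$ below, are $N^{o(1)}$. Choose $\xi_1,\dots,\xi_k$ independently with law $\sigma$, and put
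\[
\cB(s)=\{h\in\ZZ:|h|\le sN^2,\ \|h\xi_i\|\le s\text{ for all }i\}.
\]

The number of our $M$ integers that lie in $\cB(t)$ has expectation at least $\delta^kM$, and it never exceeds $M$. So $|\cB(t)|\ge\delta^kM/2$ with probability at least $\delta^k/2$.

Call a pair $(h,s)$ \emph{bad} if $|h|\le N^2$, if $s\in[N^{-2},1]$ is a power of $2$, and if $\sigma(\{\|h\xi\|\le s\})<\delta N^{-3/k}$. A bad pair has $h\in\cB(s)$ with probability at most $\delta^kN^{-3}$, and there are $O(N^2L)$ pairs. We may therefore fix the $\xi_i$ so that $|\cB(t)|\gtrsim M$ and no bad pair has $h\in\cB(s)$. Note that $\delta N^{-3/k}\gtrsim1$.

For $s<1/2$, the elements of $\cB(s)$ correspond to the points of supremum norm at most $s$ in the lattice
\[
\{(h/N^2,\,h\xi_1-n_1,\dots,h\xi_k-n_k):h,n_i\in\ZZ\}\subset\RR^{k+1}.
\]
Let $\lambda_1\le\dots\le\lambda_{k+1}$ be its successive minima, so that $\lambda_1\ge N^{-2}$. The standard lattice point count \cite[Section 3.5]{tv} gives
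\[
|\cB(s)|\asymp_k\prod_i\max\{1,s/\lambda_i\}.
\]
If $\lambda_2>t$, then $\lambda_1\lesssim t/M$. A shortest vector has $h\ne0$, and it gives (i) on rounding $\lambda_1$ up to a power of $2$. If $\lambda_2\le t$, then $|\cB(t')|\gtrsim(t'/t)^2|\cB(t)|$, which gives (ii).
\end{proof}

\subsection{The iteration}

Apply Lemma \ref{dilate}, and then Lemma \ref{bohr} with $M\gtrsim H/A$ and $t'\asymp Q^{-1/2}$. This is allowed because $t\lesssim1/Q$ and $M\gtrsim Q$. In case (i) we have $s\lesssim D/H\le1/(QA)$, which contradicts Lemma \ref{rankone}.

So (ii) holds. Let $\mathcal S$ be the set of integers that it provides, and put $T=\lfloor1/(4t')\rfloor$. Define $\nu'\ge0$ by
\[
\wh{\nu'}(\xi)=\frac1{|\mathcal S|}\sum_{h\in\mathcal S}\Big|\frac1T\sum_{j\le T}e(jh\xi)\Big|^2-\frac1T.
\]
Then $\|\nu'\|_1\le1$, and $\nu'$ is supported on nonzero integers in $[-N^2,N^2]$. Moreover $\int\wh{\nu'}\,d\sigma\gtrsim1$, and hence $\int|\wh{\nu'}|^2\,d\sigma\gtrsim1$. By the divisor bound and $A\ge QD^2$,
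\[
\|\nu'\|_\infty\lesssim\frac1{T|\mathcal S|}\lesssim\frac{t^2}{Mt'}\lesssim\frac{D^2Q^{1/2}}{AH}\le\frac1{HQ^{1/2}}.
\]
Thus \eqref{conc} holds for the same $\sigma$ with $HQ^{1/3}$ in place of $H$.

After $O(1/\varepsilon)$ repetitions we reach $H>N^3$. Then $|\wh\nu|\ll1/N$ for every $\nu\in\cM(H)$, so \eqref{conc} is false. This contradiction proves Proposition \ref{typeII}. \qed

\part{Detecting the primes}

\section{The major arcs}

We now pass from minor arc estimates to a nonnegative model. Let $Q=N^\varepsilon$ and $\phi(y)=\max\{0,1-N\|y\|/Q^2\}$. For a function $u$, define $\bar u$ by $\wh{\bar u}=\wh u\phi$. Thus $\bar u$ is the average of $u$ against a nonnegative Fej\'er kernel of width $N/Q^2$.

\begin{lemma}\label{major}
Let $H\ge Q$ and $DQ^2\le N^{1/4}$. Let $u\ll L$ be supported on the $n\in I$ with $P^-(n)>DQ$. Suppose that
\begin{equation}\label{BV}
\sum_{k\le DQ^2}\max_{(b,k)=1}\max_{y}\Big|\sum_{\substack{n\le y\\n\equiv b\,(k)}}u(n)-\frac1{\varphi(k)}\sum_{n\le y}u(n)\Big|\ll\frac N{Q^{10}},
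\end{equation}
and that
\begin{equation}\label{minor}
\|u\omega'\|_{H,Q}\ll N^{-c}\quad\text{for every reduced sieve $\omega'$ of level $DQ$.}
\end{equation}
Then every reduced main sieve $\omega$ of level $D$ satisfies
\[
uR\omega\approx_HV^{-1}\cV(\omega)\,\bar uR1_I.
\]
\end{lemma}

\begin{proof}
Take $R^+$ of level $Q$ and put $F=uR^+\omega$, so that $F\approx_HuR\omega$. The non-reduced classes of $R^+\omega$ do not meet the support of $u$, so \eqref{minor} applies to $F$. Below, $j/q$ runs over the reduced fractions with $q\le Q$.

Let $\mathfrak c(j/q)$ be the mean of $R^+(b)\omega(b)e(jb/q)$ over the reduced classes $b$ to a common multiple of all the moduli. A class modulo $d$ contributes at most $1/\varphi([d,q])$ times its coefficient. Hence $\mathfrak c(j/q)\ll(L\tau(q))^{O(1)}/q$. Split $n$ into classes modulo $[d,q]$, and use \eqref{BV} with partial summation. For $|y|\le Q^2/N$ this gives
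\[
\wh F(j/q+y)=\mathfrak c(j/q)\wh u(y)+O(NQ^{-6}).
\]

The functions $\phi(\xi-j/q)$ have disjoint supports, of total measure $O(Q^4/N)$. Their sum is $1+O(1/Q)$ outside $\mm(Q)$. Together with \eqref{minor}, this shows that
\[
F\approx_H\bar u(n)\sum_{j/q}\mathfrak c(j/q)e(-jn/q).
\]
The summands have disjoint Fourier supports. By \eqref{coset} and \eqref{div2}, those with $P^+(q)>z$ may be dropped.

Now let $q$ be $z$-smooth. By the Chinese remainder theorem, $\mathfrak c(j/q)$ equals $V^{-1}\cV^*$ times the mean of $\rho(n)R^+(n)e(jn/q)$ over a period. Here
\[
\cV^*=\sum_{d,r}\frac{\lambda(d,r)}{\varphi(d)}=\cV(\omega)+O(L^{O(1)}/z).
\]
Since $0\in\cH$, we have $|\rho R^+-R^+|\le R^+-R$. By Bessel's inequality, Lemma \ref{FL} and the disjointness of the Fourier supports, we may therefore omit the factor $\rho(n)$. As $R^+$ has level $Q$, the sum over $j/q$ then becomes the complete Fourier expansion of $V^{-1}\cV^*R^+$. Hence $F\approx_HV^{-1}\cV(\omega)\bar uR^+$.

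Finally, we may restrict to $I$ because of the decay of the Fej\'er kernel, and we may replace $R^+$ by $R$ by Lemma \ref{FL}.
\end{proof}

\section{Proof of Key Proposition \ref{KP2}}

We may assume that $\varepsilon\le1/25$. Put $Q=N^{\varepsilon/8}$ and $u(n)=1_{\PP\cap I}(n)\log n$. Higher prime powers are harmless in $\ell^2$, so we pass freely between $u$ and $\Lambda1_I$. By \eqref{charsum}, $\bar u=1+O(1/Q)$ on $I$, except within $N/Q$ of the endpoints. By Lemmas \ref{except} and \ref{major}, it is therefore enough to verify \eqref{BV} and \eqref{minor}.

The moduli in \eqref{BV} are at most $N^{1/4}$. Follow the usual proof of the Bombieri--Vinogradov theorem \cite[Chapter 28]{dav}, using \eqref{charsum} for conductors up to $N^{1/16}$ and Vaughan's mean value theorem for larger ones. The result is $\lesssim N^{15/16}$, which suffices.

For \eqref{minor}, put $D'=DQ$ and $U=\max\{N^{1/6},QD'^2\}$. Then
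\[
N^{1/3}\le U^2\le N^{1/2},\qquad QU^2D'\le H.
\]
Let $\mu_0=\mu1_{[1,N^{1/3}]}$. On $[1,N]$ we have Heath-Brown's identity \cite{hb}
\[
\Lambda=\sum_{j=1}^3(-1)^{j-1}\binom3j\,\mu_0^{\star j}\star1^{\star(j-1)}\star\log.
\]
Split each variable into ranges $[M_i,(1+\Delta)M_i)$, where $\Delta=N^{-c'}$. Keep only the boxes on which the product lies in $I$, and replace the logarithm by a constant on each range. The total error has squared $\ell^2$ norm $\lesssim\Delta N$, and there are $\Delta^{-O(1)}$ boxes. It suffices to save a power of $N$ for each box, with an exponent independent of $c'$, and then to take $c'$ small.

Suppose that some subproduct $A$ of the $M_i$ lies in $[U,U^2]$. One of its factors is at least $N^{1/36}\ge Q$. So Proposition \ref{typeII} applies, with level $D'$.

Otherwise the $M_i\le U^2$ have product less than $U$. At most two variables remain, and they exceed $N^{1/3}$, so they carry the coefficient $1$. The largest is $\gg(N/U)^{1/2}$. Thus the box has the form $\gamma\star1_{J'}$, where $J'$ is an interval and $\gamma$ is divisor-bounded and supported on $a\ll(NU)^{1/2}$.

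Subdivide the range of $a$ into intervals of relative length $\Delta^{20}$. With an acceptable error in $\ell^2$, each piece becomes $(\gamma'\star1)1_J$, where $\gamma'$ is a restriction of $\gamma$ and $J$ is an interval. The periodic function $(\gamma'\star1)\omega'$ has denominators
\[
\ll(NU)^{1/2}D'\le N^{1/2}UQ^{-1/2}\le(NH)^{1/2}Q^{-1}.
\]
So Lemma \ref{typeI}(i) applies. This proves \eqref{minor}. \qed

\section{Proof of Key Proposition \ref{KP3}}

\subsection{A minorant for the primes}

Let $1/7<\vartheta\le1/6$. We define three functions, supported on the squarefree $d$ with $P^-(d)>N^\vartheta$.
\begin{itemize}
\item $\lambda_0(d)=-1$ if $\mu(d)=-1$ and $d\le N^{1/2}$. Also $\lambda_0(d)=1$ if $\mu(d)=1$ and $d\le(N/8)^{1/2}$. Otherwise $\lambda_0(d)=0$.
\item $\lambda_1$ is the indicator of the products $d\le N^{0.58}$ of three primes.
\item $\lambda_2$ is the indicator of the products $d\le N^{0.42}$ of two primes, each exceeding $N^{0.185}$.
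\end{itemize}
Put $\beta=(\lambda_0-6\lambda_1-\lambda_2)\star1$. Then $|\beta|\le C_1$ on $[1,N]$ for an absolute constant $C_1$.

\begin{lemma}\label{minorant}
For squarefree $n\in I$ we have $\beta(n)\rho(n,N^\vartheta)\le1_\PP(n)$. Moreover, there are $\vartheta<1/6$ and $c_1>0$ such that
\[
\sum_{n\in I}\beta(n)\rho(n,N^\vartheta)=(c_1+o(1))|I|/L.
\]
\end{lemma}

\begin{proof}
Let $n=p_1\cdots p_j\in I$ with $N^\vartheta<p_1<\dots<p_j$, so that $j\le6$. By construction,
\[
(\lambda_0\star1)(n)\le S(n):=\sum_{d\mid n,\ d<\sqrt n}\mu(d).
\]
For $j=1$ we have $S(n)=1$. For even $j$, the symmetry $d\mapsto n/d$ gives $S(n)=0$. For $j=3$ we have $S(n)=-2$ if $p_3<\sqrt n$, and $S(n)=0$ otherwise.

For $j=5$ every $p_i$ is below $\sqrt n$, so $S(n)\le1-5+10=6$. If $p_1p_2p_3\le N^{0.58}$, this is cancelled by $6\lambda_1$. Otherwise we find in turn that
\[
p_4p_5<N^{0.42},\qquad p_3<N^{0.21},\qquad p_1p_2>N^{0.37},\qquad p_2>N^{0.185}.
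\]
Then $\lambda_2$ counts all six pairs from $p_2,\dots,p_5$. This proves the inequality.

By the prime number theorem, the sum in the lemma is $(c(\vartheta)+o(1))|I|/L$. Here $c(\vartheta)$ is a finite sum of integrals over polytopes, and it is continuous in $\vartheta$. So it suffices to show that $c(1/6)>0$.

Take $\vartheta=1/6$. The functions $\lambda_0\star1$ and $S$ differ for only $o(N/L)$ of our $n$, and now $S(n)=6\ge0$ whenever $j=5$. The case $j=3$ contributes $-2I_3$, where
\[
I_3=\iint_{1/6<t_1<t_2<1-t_1-t_2<1/2}\frac{dt_1\,dt_2}{t_1t_2(1-t_1-t_2)}=\int_{1/6}^{1/4}\frac{-\log(1-2t)}{t(1-t)}\,dt+\int_1^2\frac{\log x}{1+x}\,dx.
\]
We substituted $x=1/t_1-2$ in the range $t_1>1/4$. The first integrand is a power series with positive coefficients, so it is convex. The trapezium rule bounds its integral by
\[
\tfrac1{24}\big(\tfrac{36}5\log\tfrac32+\tfrac{16}3\log2\big)<0.2757.
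\]
By Chebyshev's integral inequality, the second integral is at most $(2\log2-1)\log\frac32<0.1567$.

Buchstab's function is below $0.57$ on $[2,\infty)$. So for $d\le N^{0.58}$, at most $3.42|I|/(dL)$ multiples of $d$ in $I$ have no prime factor up to $N^{1/6}$. Bounding each integrand by its maximum on the relevant simplex, we get
\[
\sum_d\frac{\lambda_1(d)}d\le6^3\cdot\frac{0.08^3}{36}+o(1)<0.0031,\qquad\sum_d\frac{\lambda_2(d)}d\le\frac{0.05^2}{4\cdot0.185^2}+o(1)<0.0183.
\]
Altogether,
\[
c(1/6)\ge1-2(0.2757+0.1567)-3.42\,(6\cdot0.0031+0.0183)>0.009.\qedhere
\]
\end{proof}

\subsection{Decomposing the minorant}

Fix $\vartheta$ as in the lemma, and let $H=N^{1/6}$. Let $\eta\in(0,10^{-6})$ be a small absolute constant, and put
\[
\delta_0=\min\{\eta/200,\ (1/6-\vartheta)/3\},\qquad D=Q=N^{\delta_0}.
\]
Take $\omega^\pm$ from Lemma \ref{LS} with $y=N^\eta$ and level $N^{\sqrt\eta}$. Define
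\[
\omega_1=\beta\omega^+-C_1(\omega^+-\omega^-),\qquad u(n)=1_I(n)\beta(n)1_{N^\eta<P^-(n)\le N^\vartheta}.
\]
Then
\[
0\le\beta(n)\rho(n,N^\eta)-\rho(n)\omega_1(n)\le2C_1\rho(n)(\omega^+-\omega^-)(n).
\]
By the fundamental lemma and Lemma \ref{LS}, the right-hand side has mean $O(\eta^{-1}e^{-1/\sqrt\eta}/L)$ on $I$. We fix $\eta$ so small that this mean is at most $c_1/(2L)$.

On $I$ we have $\beta(n)\rho(n,N^\vartheta)=\beta(n)\rho(n,N^\eta)-u(n)$. Lemma \ref{minorant} therefore gives
\begin{equation}\label{sandwich}
\rho\omega_1-u\le1_\PP\le\rho\omega^+
\end{equation}
on $I$, outside a set of size $O(N^{1-\vartheta})$ which is harmless in $\ell^2$. It also gives
\begin{equation}\label{positive}
\sum_{n\in I}(\rho\omega_1-u)(n)\ge(c_1/2+o(1))|I|/L.
\end{equation}

\subsection{The Type I terms}

Let $\omega$ be as in Key Proposition \ref{KP3}. The main sieves $\omega_1\omega$ and $\omega^+\omega$ have level $N^{0.582}$, and $0.582<7/12$. The mean of a product of two main sieves differs from the product of their means by $O(L^{O(1)}/z)$, provided that their classes are incompatible whenever the moduli have a common factor. That is the case here, since $\omega$ is reduced. So \eqref{kp1} gives
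\begin{equation}\label{t1terms}
R\omega_1\omega1_I\approx_H\cV(\omega_1)\cV(\omega)R1_I,\qquad R\omega^+\omega1_I\approx_H\cV(\omega^+)\cV(\omega)R1_I.
\end{equation}
We have $\cV(\omega^+)\ll1/(VL)$. The upper bound in Key Proposition \ref{KP3} now follows from \eqref{sandwich} and Lemma \ref{except}.

\subsection{The Type II term}

The value $\beta(n)$ does not depend on the prime factors of $n$ up to $N^\vartheta$. Hence
\[
u(n)=1_I(n)\sum_{\substack{pb=n\\N^\eta<p\le N^\vartheta}}\beta(b)1_{P^-(b)\ge p}.
\]
For fixed $b$ the prime $p$ runs over an interval. So for nonprincipal $\chi$ and any $y$, \eqref{charsum} gives
\[
\sum_{n\le y}u(n)\chi(n)\lesssim\sum_{b\le N^{1-\eta}}(N/b)^{7/8}\ll N^{1-\eta/8}.
\]
This proves \eqref{BV}.

Apply the same argument to the trivial character, and use Mertens' theorem for the prime factors of $b$. It shows that there is a constant $c_2$ such that $u$ has mean $(c_2+o(1))/L$ on every subinterval of $I$ of length at least $N/Q^3$. Thus $\bar u=(c_2+o(1))/L$ uniformly on $I$, except within $N/Q$ of the endpoints.

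To prove \eqref{minor}, split $p$ into ranges $(A,(1+\Delta)A]$ with $\Delta=N^{-c'}$. In each range, replace the conditions $pb\in I$ and $P^-(b)\ge p$ by $Ab\in I$ and $P^-(b)>(1+\Delta)A$. This affects only those $n$ that lie within $O(\Delta N)$ of an endpoint of $I$ or have two prime factors in a single range. There are $\lesssim\Delta N$ such $n$. Each of the $O(L/\Delta)$ resulting convolutions is covered by Proposition \ref{typeII} with level $DQ=Q^2$, because
\[
Q^5\le N^\eta\le A\le N^\vartheta\le H/Q^3.
\]
Taking $c'$ small gives \eqref{minor}.

Lemma \ref{major} and \eqref{t1terms} now show that
\[
(\rho\omega_11_I-u)R\omega\approx_H\kappa\,\cV(\omega)R1_I,
\]
where $\kappa(n)=\cV(\omega_1)-(c_2+o(1))/(VL)$ uniformly on $I$. By the fundamental lemma, $\rho\omega_1$ has mean $V\cV(\omega_1)+O(L^{-B})$ on $I$. So \eqref{positive} gives $\kappa(n)\ge c_1/(3VL)$. Since $\omega$ and $g$ are nonnegative, the lower bound in Key Proposition \ref{KP3} follows from \eqref{sandwich} and Lemma \ref{except}, with $c_0=c_1/3$. \qed

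\begin{thebibliography}{99}

\bibitem{akeno} M.~Akeno, \emph{On the level of distribution of Goldbach primes and its applications}, arXiv:2606.29559.

\bibitem{chen} J.~R. Chen, \emph{On the representation of a larger even integer as the sum of a prime and the product of at most two primes}, Sci. Sinica 16 (1973).

\bibitem{dav} H.~Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, 2000.

\bibitem{dfi} W.~Duke, J.~Friedlander and H.~Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. 141 (1995).

\bibitem{fm} K.~Ford and J.~Maynard, \emph{On the theory of prime-producing sieves}, arXiv:2407.14368.

\bibitem{fs} J.~Fox and B.~Sudakov, \emph{Dependent random choice}, Random Structures Algorithms 38 (2011).

\bibitem{fi} J.~Friedlander and H.~Iwaniec, \emph{Opera de cribro}, Amer. Math. Soc., 2010.

\bibitem{gal} P.~X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).

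\bibitem{gold} D.~A. Goldston, \emph{On Hardy and Littlewood's contribution to the Goldbach conjecture}, Proceedings of the Amalfi Conference on Analytic Number Theory, 1992.

\bibitem{gt1} L.~Grimmelt and J.~Ter\"av\"ainen, \emph{The exceptional set in Goldbach's problem with almost twin primes}, arXiv:2207.08805.

\bibitem{gt2} L.~Grimmelt and J.~Ter\"av\"ainen, \emph{The exceptional set in Goldbach's problem with two Chen primes}, arXiv:2508.16400.

\bibitem{hl} G.~H. Hardy and J.~E. Littlewood, \emph{Some problems of `Partitio Numerorum' V}, Proc. London Math. Soc. 22 (1924).

\bibitem{hb} D.~R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. 34 (1982).

\bibitem{ll} H.~Li and Z.~Liu, \emph{Fourth moments of prime exponential sums and exceptional sets for sums and differences of primes}, arXiv:2610.26756.

\bibitem{mat} K.~Matom\"aki, \emph{A Bombieri--Vinogradov type exponential sum result with applications}, J. Number Theory 129 (2009).

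\bibitem{mr} K.~Matom\"aki and M.~Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).

\bibitem{mrt} K.~Matom\"aki, M.~Radziwi\l\l{} and T.~Tao, \emph{Fourier uniformity of bounded multiplicative functions in short intervals on average}, Invent. Math. 220 (2020).

\bibitem{ms} K.~Matom\"aki and X.~Shao, \emph{Vinogradov's three primes theorem with almost twin primes}, Compos. Math. 153 (2017).

\bibitem{may} J.~Maynard, \emph{Small gaps between primes}, Ann. of Math. 181 (2015).

\bibitem{mv} H.~L. Montgomery and R.~C. Vaughan, \emph{The exceptional set in Goldbach's problem}, Acta Arith. 27 (1975).

\bibitem{oai} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$}, preprint, September 2026, github.com/openai/math.

\bibitem{pa} J.~Pintz and I.~Alth\"ofer, \emph{The Goldbach exceptional set: an exponent $7/12$ and conditional refinement}, arXiv:2610.15559.

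\bibitem{poly} D.~H.~J. Polymath, \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Res. Math. Sci. 1 (2014).

\bibitem{rich} H.-E. Richert, \emph{Selberg's sieve with weights}, Mathematika 16 (1969).

\bibitem{tv} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge Univ. Press, 2006.

\bibitem{tolev} D.~I. Tolev, \emph{Additive problems with prime numbers of special type}, Acta Arith. 96 (2000).

\bibitem{walsh} M.~N. Walsh, \emph{Local uniformity through larger scales}, Geom. Funct. Anal. 31 (2021).

\end{thebibliography}
\end{document}
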